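\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}

\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\dem}{\noindent\underline{\bf Proof:} }
\newcommand{\fin}{\hfill$\bullet$\par\medskip}

\begin{document}

\title{Manifolds with quadratic entry locus\\ of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
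\maketitle

{\def\thefootnote{\relax}
\footnote{\hskip-0.6cm {\it AMS mathematical classification\/}: 14N07, 14M07, 14M17, 14J45.}}

\begin{center}
{\bf Abstract}
\end{center}

Let $X^n\subsetneq\p^N$ be a smooth non-degenerate complex projective variety, and let $\delta=2n+1-\dim\Sec(X)$ be its secant defect. If two general points of $X$ lie on a quadric contained in $X$, this quadric has dimension at most $\delta$. When the dimension $\delta$ is reached, $X$ is called an LQEL manifold (local quadratic entry locus). This property is the starting point of F.~Zak's classification of Severi varieties \cite{lvdv,zak} and of P.-E.~Chaput's direct proof of their homogeneity \cite{chaput}. Both also use the equality $\delta=n/2$.

P.~Ionescu and F.~Russo conjectured that the quadrics alone account for homogeneity: an LQEL manifold with $\delta>0$ whose Picard group is generated by the hyperplane class should come from a homogeneous variety by linear sections and isomorphic projections (cf \cite{ir2} and \cite[\S4]{irdd}). F.~Russo settled the range $\delta\geq n/2$ and showed that $2^{\lfloor(\delta-1)/2\rfloor}$ divides $n-\delta$ \cite{russo}. Further restrictions are due to B.~Fu \cite{fu} and O.~Nash \cite{nash}. For each fixed $\delta$, these results leave infinitely many dimensions open. Here I prove the conjecture for all $\delta\geq3$, with no assumption on the dimension, the codimension or the equations of $X$.

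\medskip
\noindent{\bf Theorem.} {\it A linearly normal LQEL manifold with $\delta\geq3$ is a quadric hypersurface, or a smooth linear section of codimension $c\geq0$ of one of the following varieties:
\begin{itemize}
\item the Grassmannian $G(2,r)\subset\p(\Lambda^2\C^r)$, $r\geq5$, with $c\leq1$ and $\delta=4-c$;
\item the spinor tenfold $\mathbb S_{10}\subset\p^{15}$, with $c\leq3$ and $\delta=6-c$;
\item the Cayley plane $\mathbb{OP}^2\subset\p^{26}$, with $c\leq5$ and $\delta=8-c$.
\end{itemize}
Every other LQEL manifold with $\delta\geq3$ is an isomorphic projection of one of these.}

\medskip
As in \cite{russo}, I study the variety of lines through a general point. The new ingredient is a Lefschetz-type theorem for limits of entry loci (proposition \ref{homology}). The cases $\delta=1,2$ are not treated.

\section{Preliminary facts about LQEL manifolds and an example}

I write $h$ for the hyperplane class, $\cN_Y$ for the normal bundle of a smooth variety $Y$ in its projective space, and $\widehat T_yY$ for the tangent space to its affine cone. Projective bundles parametrize lines. An element $u\in\widehat T_yY$ gives a section of $\cN_Y(-1)$ vanishing at $y$. Its derivative at $y$ is, up to sign, the second fundamental form evaluated on $(u,\cdot)$. For $y$ and $u$ general, the rank of this derivative is the dimension of the tangent variety of $Y$ minus $\dim Y$.

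Throughout, $x\in X$ is a general point, $T=T_xX$, and $\II:S^2T\to\cN_{X,x}$ is the second fundamental form. The lines of $X$ through $x$ form a variety $L\subset\p(T)$, on which $\II$ vanishes, and $\ell_v$ is the line given by $v\in L$. An LQEL manifold is called QEL if the whole entry locus of a general point of its secant variety is a single quadric.

\begin{theo}[{\cite[\S1, Theorems 2.1 and 2.3]{russo}}]\label{russo}
Let $X$ be an LQEL manifold with $\delta>0$.
\begin{itemize}
\item[a:] Two general points lie on a unique $\delta$-dimensional quadric $Q\subset X$. It is smooth, and its conics have anticanonical degree $n+\delta$.
\item[b:] A general hyperplane section of $X$ is LQEL with defect $\delta-1$. A manifold is LQEL if and only if an isomorphic projection of it is. A QEL manifold whose secant variety is the ambient space is linearly normal.
\item[c:] If $\delta\geq3$, then $X$ is Fano of index $(n+\delta)/2$ and $\mathrm{Pic}(X)=\mathbb Zh$. Moreover $L$ is a QEL manifold of dimension $(n+\delta)/2-2$ and defect $\delta-2$, with $\Sec(L)=\p(T)$. Its general entry locus consists of the lines through $x$ in a quadric $Q\ni x$.
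\end{itemize}
\end{theo}

\begin{theo}[\cite{ircc}]\label{cc}
A linearly normal manifold of dimension $\nu$ on which two general points lie on a smooth conic is Fano with Picard group $\mathbb Zh$, or is one of the following: the Veronese variety $v_2(\p^\nu)$; its projection from the span of $v_2(\p^s)$, $0\leq s\leq\nu-2$; a Segre product of two projective spaces; a hyperplane section of $\p^a\times\p^b$ with $a,b\geq2$.
\end{theo}

I also need the negativity lemma in the following form (cf \cite[Lemma 3.3]{birkar}).

\begin{lemm}\label{neg}
Let $G$ be an exceptional $\Q$-divisor of a projective birational morphism between smooth varieties. If some coefficient of $G$ is positive, then through a very general point of some component of $G$ there passes a contracted curve $\gamma$ with $G\cdot\gamma<0$.
\end{lemm}

{\it Until the end of section 3, $X$ is an LQEL manifold with $\delta=3$.} Put $n=2\nu+1$. Then $L\subset\p^{2\nu}$ has dimension $\nu$, and its entry loci are conics. For every $v\in L$ we have $T_X|_{\ell_v}=\cO(2)\oplus\cO(1)^\nu\oplus\cO^\nu$, and the fibre at $x$ of the positive part is $\widehat T_vL$.

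We do not know yet that $X$ is an intersection of quadrics. The next two lemmas make up for this.

\begin{lemm}\label{kernel}
For $v\in L$ general, $\ker\II(v,\cdot)=\widehat T_vL$. For any $v$ with this property, $L$ is the zero scheme of $\II$ near $v$, and $\cN_X^*(2)$ is nef on $\ell_v$.
\end{lemm}

\dem The kernel contains $\widehat T_vL$, so the rank $\rho$ of $\II(v,\cdot)$ for general $v$ is at most $\nu$. Write a general $u\in T$ as $v+w$, with $v,w$ general in the cone over $L$. The tangent lines to the quadrics $Q$ fill $\Sec(X)$, so $\II(u,\cdot)$ has rank $2\nu-1$. Its image lies in $\II(v,T)+\II(w,T)$, and both summands contain $\II(v,w)=\II(u,u)/2\neq0$. Hence $\rho=\nu$, which proves the first two assertions.

The bundle $\cN_X(-1)|_{\ell_v}$ is globally generated of degree $\nu$. The fibre at $x$ of its positive part contains $\II(v,T)$, so there are at least $\nu$ positive summands. All of them therefore have degree one. \fin

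\begin{lemm}\label{quadric}
Let $\Gamma\subset X$ be a line, or a smooth conic whose plane is not in $X$, and assume that $\cN_X^*(2)|_\Gamma$ is nef. Let $\Pi\not\subset X$ be a linear space containing $\Gamma$. If the scheme $X\cap\Pi$ contains a hypersurface $D$ of $\Pi$ of degree at least two, then $D$ is a quadric and $X\cap\Pi=D$ in a neighbourhood of $\Gamma$.
\end{lemm}

\dem Choose a plane $P\not\subset X$ with $\Gamma\subset P\subset\Pi$. Write $\cI_X\cO_P=\mathcal J(-D')$, where $\mathcal J$ is the ideal of a finite scheme. The curve $D'$ contains $D\cap P$ and $\Gamma$. We get a non-zero map $\cN_X^*|_\Gamma\to\cO_P(-D')|_\Gamma$, which vanishes where $\mathcal J$ does. By nefness, $\deg D'=2$ and this map has no zero. So $D'=D\cap P$. The ideal residual to $D$ in $X\cap\Pi$ restricts to $\mathcal J$ on $P$, hence is trivial along $\Gamma$. \fin

Here is the example to keep in mind. Let $X^{11}$ be a general section of the Cayley plane by five hyperplanes, so that $L=\mathbb S_{10}\cap\p^{10}$. The quadrics through $\mathbb S_{10}$ map $\p^{15}$ onto an eight-dimensional quadric, with fibres $\p^7$. A general fibre meets $\p^{10}$ in the plane of an entry conic of $L$. A four-dimensional family of fibres meet it in a $\p^3$, and so cut quadric surfaces on $L$. The conics on these surfaces form a divisor in the eight-dimensional family of entry conics.

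Thus special conics do occur in codimension one. We shall see that one kind never occurs: conics along which a hyperplane is tangent to $L$. This will imply that the lines through a general point of $L$ form at most a curve, when $L$ has Picard number one. In the example this curve is an elliptic quintic.

\section{Homology of families of quadrics}

Let $M$ be a desingularization of the closure, in the Hilbert scheme of $X$, of the family of the quadrics $Q$. It has dimension $2n-6$. Each $m\in M$ gives a quadric $Q_m\subset X$ in a linear space $\Pi_m\simeq\p^4$. Let $\cQ\subset\cU=\p(\cE)$ be the universal families. A subscript will denote base change.

Call a reduced conic of $X$ {\it good} if its plane is not in $X$, and if $T_X$ and $\cN_X^*(2)$ are nef on it. Good conics form a smooth open subset of the Hilbert scheme, of dimension $-K_X\cdot C+n-3=2n$.

\begin{prop}\label{homology}
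Let $\gamma\to M$ be a morphism from a smooth projective curve, and $\cE'\subset\cE_\gamma$ a subbundle of rank four and degree $-d$. Assume that all fibres of $\p(\cE')$ contain a fixed plane $P$, which cuts a good conic on the corresponding quadrics. Put $Z=\cQ_\gamma\cap\p(\cE')$. Then, for every rational algebraic class $\alpha$ of codimension three on $X$,
$$\alpha\cdot Z=d\,(\alpha\cdot Q).$$
\end{prop}

The proof takes the rest of this section. The equations of the quadrics can be normalized by their restriction to $P$, so $\cQ_\gamma\in|2h|$. This settles the case $\alpha=h^3$, and we may assume that $\alpha\cdot Q=0$. Let $\beta$ be the divisor class on $M$ obtained by pushing forward $\alpha h$ from $\cQ$. As $Z$ and $h\cdot\cQ_\gamma$ differ by a multiple of a fibre, we have to prove that $\beta\cdot\gamma=0$.

Let $\widetilde M$ be the variety of pairs $(m,P)$, where $P\subset\Pi_m$ is a plane such that $P\cap Q_m$ is a good conic. It is smooth of dimension $2n$. The map $\psi:(m,P)\mapsto P\cap Q_m$ to the space of good conics is projective, and it is generically injective by theorem \ref{russo}a. So it is birational onto a connected component. We apply lemma \ref{neg} to $\pm(\beta-\psi^*\psi_*\beta)$. It shows that $\beta$ is a pull-back by $\psi$, and so proves the proposition, once we know the following:

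\medskip
\noindent$(*)$ {\it If $(m,P)$ is a very general point of an exceptional prime divisor of $\psi$, then $\beta\cdot\gamma=0$ for every contracted irreducible curve $\gamma$ through $(m,P)$.}

\medskip
Such a divisor does not dominate $M$. Otherwise, for general $m$, its planes would form a divisor in the Grassmannian of $\Pi_m$, and would therefore cover $\Pi_m$. A general point of $\cU$ would then not be isolated in its fibre over $\Sec(X)$, although both varieties have dimension $2n-2$. So our divisor is the preimage of a prime divisor $\theta\subset M$.

Fix $m\in\theta$ very general, put $\Pi=\Pi_m$, and choose a very general flag
$$p\in l\subset P\subset H\subset\Pi .$$
For $\Lambda=l$ or $P$, let $\theta_\Lambda$ be the component through $m$ of $\{m'\in\theta:\Lambda\subset\Pi_{m'}\}$. It is unique by generic smoothness, and $\gamma\subset\theta_P\subset\theta_l$. Let $F_\Lambda$ be the union of the $\Pi_{m'}$ for $m'\in\theta_\Lambda$. Let $F_{p,P}$ be the closure of the union of the $F_{l'}$, for $l'$ a general line of $P$ through $p$. Define $F_H$ in the same way, with $l'$ a general line of $H$. We get irreducible varieties
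$$\Pi\subset F_P\subset F_l\subset F_{p,P}\subset F_H .$$

\begin{lemm}\label{dimension}
If none of $F_P$, $F_l$, $F_{p,P}$ is a linear space, then $\dim F_l\geq6$ and $\dim F_H\geq8$.
\end{lemm}

\dem Clearly $\dim F_P\geq5$. Let $z$ be a general point of $P$. It is a vertex of the cone $F_P$. It is not a vertex of $F_l$. Indeed, $m$ can be replaced by a general point of $\theta_l$, so a general point of $F_l$ would be a vertex, and $F_l$ would be linear. Thus $F_P\neq F_l$. Also $F_l\neq F_{p,P}$, since otherwise $F_l=F_{l'}$ for $l'=(pz)$, and $z$ would be a vertex.

Suppose that $\dim F_H\leq7$. Then $\dim F_l=6$, and $F_H=F_{p,P}$ has dimension $7$. So $p$ is a vertex of $F_H$. As $p$ is general in $H$, every point of $H$ is a vertex. It follows that $F_H$ contains the cone over $F_l$ with vertex $z$, and is equal to it.

This cone does not change when we vary $H\supset P$, or when we replace $m$ by a general $m'\in\theta_P$. Its linear space of vertices therefore contains all these $\Pi_{m'}$. So it contains the span of $F_P$, which has dimension at least $6$. Hence $F_H=F_{p,P}$ is linear, a contradiction. \fin

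\noindent{\bf The linear case.} Assume that one of $F_P$, $F_l$, $F_{p,P}$ is a linear space $F$. It is the union of the $\Pi_{m'}$, for $m'$ in an irreducible subvariety of $M$ containing $\gamma$, and all these spaces contain the point $p\notin X$. A line of $\Pi_{m'}$ through $p$ meets every component of $Q_{m'}$. So the $Q_{m'}$ sweep out a hypersurface $D$ of $F$, contained in $X$.

As $Q_m$ is reduced, $\deg D\geq2$. By lemma \ref{quadric}, $D$ is a quadric, and $\cQ_\gamma$ is its pull-back to $\cU_\gamma$. The image of $h\cdot\cU_\gamma$ is rationally equivalent in $F$ to a multiple of $\Pi$. Intersecting with $D$, we see that the image of $h\cdot\cQ_\gamma$ is rationally equivalent in $D$ to a multiple of $Q_m$. Hence $\beta\cdot\gamma=0$.

\medskip
\noindent{\bf The non-linear case.} Now $\dim F_l\geq6$ and $\dim F_H\geq8$. Let $K$ be the surface cut on the Grassmannian of lines of $H$ by two general Pl\"ucker hyperplanes. A general plane of $H$ contains exactly one line of $K$. Let $Y$ be a desingularization of the closure in $K\times M$ of
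$$\{(l',m'):l'\in K\text{ general},\ m'\in\theta_{l'}\}.$$
Since $K$ is general, the image of $\cU_Y$ in $\p^N$ has dimension
$$\min(\dim F_l+2,\dim F_H)\geq8.$$
Fix an equation $f$ of $Q_m$ in $\Pi$.

\begin{lemm}\label{equation}
There is a section $f'$ of $\cO(2)$ on $\cU_Y$ which coincides with $f$ on the lines $l'$, vanishes on $\cQ_Y$, and whose zero set is mapped into $X$.
\end{lemm}

\dem Let $R$ be the scheme residual to $Q_m$ in $X\cap\Pi$. By lemma \ref{quadric} it has dimension at most $2$. So $R\cap H$ has dimension at most $1$, and contains no line of $K$.

If $Q_m\cap H$ is irreducible, it contains no line of $K$ either. If it is a pair of planes, the lines of $K$ which it contains are general lines of these planes, hence components of good conics. In both cases $\cN_X^*(2)$ is nef on every line of $K$ contained in $X$.

Locally on $Y$, let $f_0$ be an equation of $\cQ_Y$. At a general point of $Y$, both $l'\cap Q_{m'}$ and $l'\cap Q_m$ are equal to the length two scheme $l'\cap X$. So $f|_{l'}=uf_0|_{l'}$ for some rational function $u$ on $Y$. Put $f'=uf_0$; this does not depend on the choice of $f_0$.

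For a form $g$ vanishing on $X$, write $g|_\Pi=fg_1$ and $g|_{\Pi_{m'}}=f_0g_0$. Then
$$u\,g_1|_{l'}=g_0|_{l'} .$$
At any point of $Y$ we have $l'\not\subset R$, so we can choose $g$ with $g_1|_{l'}\neq0$. Hence $u$ is regular. At a zero of $u$, every $g_0$ vanishes on $l'$. Then $l'\subset X$, and $X\cap\Pi_{m'}$ differs from $Q_{m'}$ along $l'$. Lemma \ref{quadric} gives $\Pi_{m'}\subset X$. \fin

\begin{lemm}\label{lefschetz}
The pull-back of $\alpha$ to $\{f'=0\}$ extends to a class $\tilde\alpha\in H^6(\cU_Y,\Q)$.
\end{lemm}

\dem Let $\varphi:\cU_Y\to F$ be the Stein factorization of the map to $\p^N$. The section $f'$ descends to $F$. Its zero set $D$ is an ample divisor, mapped into $X$. Let $IC$ be the intersection complex of $F$, normalized to be $\Q$ in degree $0$ on the smooth locus. The natural map $\Q_F\to R\varphi_*\Q$ factors through $\Q_F\to IC$ \cite{bbfgk}.

As $F-D$ is affine of dimension at least $8$, Artin's vanishing theorem gives $H^7_c(F-D,IC)=0$. So the image of $\alpha$ in $H^6(D,IC|_D)$ lifts to $H^6(F,IC)$. Take for $\tilde\alpha$ the image of such a lift. \fin

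We can now prove $(*)$. As $(m,P)$ is very general, $\gamma$ deforms with $P$. So there are a smooth projective threefold $W$, a generically finite map $t\mapsto P_t$ from $W$ to the space of planes of $H$, and, for general $t$, a curve $\gamma_t\subset\theta_{P_t}$ through $m$, varying algebraically, with $\beta\cdot\gamma_t=\beta\cdot\gamma$.

We lift $\gamma_t$ to $Y$ by means of the line of $K$ contained in $P_t$. After resolving, we get a smooth projective fourfold $G\to W$ and a morphism $G\to Y$. The general fibre of $G\to W$ is the normalization of $\gamma_t$, and I denote it in the same way.

Let $\p(\cP)\subset\cU_G$ be the bundle of the planes $P_t$. On it $f'=f$, since for general $t$ both forms define the same conic, and they agree on a line. The zero divisor of $f$ in $\p(\cP)$ is mapped into the {\it surface} $Q_m\cap H$, on which $\alpha$ vanishes. Thus $\tilde\alpha h=0$ on $\p(\cP)$. The relation
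$$h^3+c_1(\cP)h^2+c_2(\cP)h+c_3(\cP)=0$$
now gives $\tilde\alpha\,c_3(\cP)=0$. But $\cP$ comes from the tautological bundle on the space of planes of $H$, whose third Chern class has degree $-1$. So $c_3(\cP)$ is a non-zero multiple of the class of a fibre of $G\to W$, and
$$\tilde\alpha\cdot(\gamma_t\times P_t)=0 .$$
In $\cU_{\gamma_t}$, the class of $\gamma_t\times P_t$ is $h^2+ah[\Pi]$, where $a=\deg\cE_{\gamma_t}$. Moreover $f'$ is an equation of $\cQ_{\gamma_t}$. Therefore
$$\beta\cdot\gamma_t=2\tilde\alpha h^2=-2a\,\tilde\alpha h[\Pi]=-a\,(\alpha\cdot Q_m)=0 .$$
This proves $(*)$ and proposition \ref{homology}. \fin

\section{Conics on the variety of lines}

In this section I assume moreover that $L$ is Fano with $\mathrm{Pic}(L)=\mathbb Zh$. Its index is $(\nu+1)/2$ by theorem \ref{russo}a, so we can write $\nu=2k+3$ with $k\geq0$. The aim is to prove that $k\leq1$.

Let $L^\circ\subset L$ be a dense open set of points $v$ which satisfy lemma \ref{kernel}, and such that $T_L$ is nef on all lines and smooth conics through $v$. Put
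$$\Omega=\{(v,w)\in L^\circ\times L^\circ:\II(v,w)\neq0\}.$$
Let $\overline\cC$ be the closure of the family of entry conics in the Hilbert scheme of $L$, and $\cC$ the open set of those which contain a pair $(v,w)\in\Omega$. The line $(vw)$ is not in $L$, so a conic $C\in\cC$ is reduced and each of its components meets $L^\circ$. The Hilbert scheme is therefore smooth at $C$, of dimension $-K_L\cdot C+\nu-3=2\nu-2$. This is also the dimension of $\overline\cC$, so $\overline\cC$ is a component and $\cC$ is smooth.

The triples $(C,v,w)$ form a smooth variety $\cC_2$. The map $\mu:\cC_2\to\Omega$ is projective and birational.

Let $\p(A)$ be the plane of $C\in\cC$. The restriction of $\II$ to $A$ is the product of a non-zero vector by an equation of $C$. Hence the natural map $\cO_C\simeq\cN_{C/\p(A)}(-2)\to\cN_L(-2)|_C$ vanishes nowhere. Let $\cG$ be its cokernel. All twists being by $h$, we have an exact sequence
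\begin{equation}\label{suite}
0\to\cN_{C/L}(-1)\to(T/A)\otimes\cO_C\to\cG(1)\to0 .
\end{equation}
The bundles $\cG$ and $\cN_{C/L}(-1)$ have rank $\nu-1$ and Euler characteristic $0$. So we get two determinantal divisors in $\cC$:
$$\Theta=\{C:H^1(\cG)\neq0\},\qquad\Theta'=\{C:H^0(\cN_{C/L}(-1))\neq0\}.$$

As $\cO_C(1)\simeq\cO_C(v+w)$, the preimage of $\Theta'$ in $\cC_2$ is the ramification locus of $\mu$, that is, its exceptional locus. In particular $\Theta'\neq\cC$. By duality $H^1(\cG)^*=H^0(\cN_L^*(1)|_C)$, so $C\in\Theta$ if and only if some hyperplane is tangent to $L$ along $C$. Terracini's lemma shows that $\Theta\neq\cC$.

\begin{lemm}\label{inclusion}
Every component of $\Theta$ is a component of $\Theta'$.
\end{lemm}

\dem Let $\mathbb S$ be the $\p^1$-bundle of secant lines over the Hilbert square of $L$. It has Picard number three. Let $\xi$ be the pull-back of $h$ by $\mathbb S\to\p(T)$, and let $\Xi\subset\mathbb S$ be the universal subscheme, which is mapped onto $L$.

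Let $D\subset\mathbb S$ be the preimage of a prime divisor of the Hilbert square. I claim that its image in $\p(T)$ has codimension at most one. If not, $D$ has degree $0$ on a general fibre of $\mathbb S\to\p(T)$, as do the independent classes $\xi$ and $\Xi$. So $D\equiv a\xi+b\Xi$. A curve mapped onto a general line misses $D$ and $\Xi$, whence $a=0$. A fibre of the $\p^1$-bundle then gives $b=0$, which is absurd.

Now let $\Theta_1$ be a component of $\Theta$ which is not in $\Theta'$. The pairs of points on its conics fill a divisor, so by the claim their planes sweep out a hypersurface. The map from the universal plane over $\cC$ to $\p(T)$ is birational. It is therefore \'etale at a general point lying over $\Theta_1$. On the other hand, if a hyperplane is tangent to $L$ along $C$, then (\ref{suite}) shows that a deformation of $C$ in $L$ keeps its plane inside this hyperplane to first order. This is a contradiction. \fin

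\begin{lemm}\label{degrees}
There is an integer $\kappa$ with the following property. Let $\gamma$ be a smooth projective curve with a non-constant map to a fibre of $\mu$. Let $\p(\cF)\to\gamma$ be the bundle of the planes of its conics, and $d=-\deg\cF>0$. Then
$$\Theta\cdot\gamma=\kappa d,\qquad\Theta'\cdot\gamma=-(\kappa+1)d .$$
\end{lemm}

\dem Let $(v,w)$ be the image of $\gamma$ in $\Omega$, and let $S\subset\p(\cF)$ be the family of conics. The condition that $(v,w)$ be sent to $1$ normalizes their equations. So $S\in|2h|$ and $\cG=\cN_L(-2)/\cO_S$. I write $\pi$ for all the projections to $\gamma$. By definition,
$$\Theta\cdot\gamma=-\deg R\pi_*\cG,\qquad\Theta'\cdot\gamma=-\deg R\pi_*\cN_{C/L}(-1).$$
The sum of the two constant sections $v,w$ differs from $h$ by a pull-back from $\gamma$, and $\cG(1)$ has degree $0$ on each of them. As $\cG$ has Euler characteristic $0$ on the fibres, $R\pi_*\cG(1)$ and $R\pi_*\cG$ have the same degree. Then (\ref{suite}) gives
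\begin{equation}\label{sum}
\Theta\cdot\gamma+\Theta'\cdot\gamma=-d .
\end{equation}

We now go back to $X$. By theorem \ref{russo}c and specialization, the cone with vertex $x$ over a conic of $\overline\cC$ lies in some $Q_m$. After a finite base change, which is harmless, we can thus map $\gamma$ to $M$. Let $Z$ be the family of these cones. It is cut on $\cQ_\gamma$ by $\p(\cE')$, where $\cE'=\cO\oplus\cF$ has degree $-d$. All the cones contain $\ell_v\cup\ell_w$, which is a good conic by lemma \ref{kernel}. So proposition \ref{homology} applies to $Z$.

The virtual tangent bundle of $Z\to\gamma$ is $\cE'(1)-\cO-\cO(2)$. Its Todd class has the form $A_0(h)+d\,[\mathrm{fibre}]\,A_1(h)$, for universal power series $A_0$ and $A_1$. By Grothendieck--Riemann--Roch and proposition \ref{homology},
$$\deg R\pi_*(T_X^*|_Z)=\kappa_0d,\qquad\text{where}\quad
\kappa_0=\int_Q\mathrm{ch}(T_X^*)\bigl(A_0(h)+hA_1(h)\bigr).$$
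The same formula holds, with $d=1$, for a general pencil of hyperplane sections of $Q$. Hence $\kappa_0$ is an integer.

Let $\rho:\widetilde Z\to S$ be the $\p^1$-bundle of the rulings of the cones. The map $\sigma:\widetilde Z\to Z$ satisfies $R\sigma_*\cO=\cO$, because a conic is projectively normal and has $H^1(\cO(j))=0$ for $j\geq0$. The splitting of $T_X$ on the lines through $x$ gives $\rho_*T_X^*=\cN_L^*(1)|_S$ and $R^1\rho_*T_X^*=\cO_S$. Therefore
$$\deg R\pi_*(\cN_L^*(1)|_S)=\kappa_0d .$$
Finally $\omega_{S/\gamma}=\cO(-1)\otimes\pi^*\det\cF^*$, and $\cN_L^*(1)$ has Euler characteristic $-1$ on the fibres. By relative duality, $\deg R\pi_*(\cN_L(-2)|_S)=\kappa_0d-d$. With (\ref{sum}), this proves the lemma for $\kappa=1-\kappa_0$. \fin

\begin{prop}\label{empty}
The divisor $\Theta$ is empty.
\end{prop}

\dem If not, lemma \ref{inclusion} shows that $\Theta$ and $\Theta'$ both give non-zero effective $\mu$-exceptional divisors. Lemmas \ref{neg} and \ref{degrees} yield $\kappa<0$ for the first and $\kappa+1>0$ for the second. No integer satisfies both. \fin

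Now fix a general point $v\in L^\circ$. Let $\II':S^2T'\to N'$ be the second fundamental form of $L$ at $v$; both $T'$ and $N'$ have dimension $2k+3$. The lines of $L$ through $v$ form a smooth variety $B\subset\p(T')$ of pure dimension $k$, possibly empty or reducible. Write $\ell_a$ for the line given by $a\in B$.

The differential of $\II$ maps $\cN_L(-2)$ to a trivial bundle, injectively at $v$. It identifies $\II'$, up to a constant, with the restriction of $\II$ to $\widehat T_vL$. As $L$ is defined by $\II$ near $v$, the base locus of $\II'$ is exactly $B$.

For $a\in B$, the bundle $\cN_L(-2)|_{\ell_a}$ has degree $-k-1$. It embeds in a trivial bundle, and its twist by $\cO(1)$ is globally generated. So it is $\cO^{k+2}\oplus\cO(-1)^{k+1}$. The map $T\to H^0(\cN_L(-1)|_{\ell_a})$ is onto, since $H^1(\widehat TL|_{\ell_a})=0$. It follows that the fibre at $v$ of the trivial part is $N'_a:=\II'(a,T')$.

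\begin{lemm}\label{transversal}
There are components $B_1,B_2$ of $B$, possibly equal, whose join has dimension $2k+1$, and such that $N'_a+N'_{a'}=N'$ for all $(a,a')\in B_1\times B_2$ with $\II'(a,a')\neq0$.
\end{lemm}

\dem The tangent lines to the entry conics fill $\p(T)$. So $\II'(u,\cdot)$ is invertible for general $u$, and its determinant defines a hypersurface of $\p(T')$. Let $u$ be a general point of a component of this hypersurface. As this component has dimension $2k+1$, the point $u$ lies neither on $B$ nor on a tangent line to $B$.

Consider the map which sends a smooth pointed conic of $\cC$ to its tangent direction in $\p(T_L)$. It is birational, and is ramified exactly over $\Theta'$. So the tangent directions of the smooth conics of $\Theta'$ have codimension at least two, and $u$ is not one of them.

Let $C\in\overline\cC$ be a limit of entry conics through $v$ whose tangent directions tend to $u$. Suppose that $C$ is smooth at $v$. Since $u\notin B$, the conic $C$ is then smooth, and lies in $\cC-\Theta'$. Thus $H^1(\widehat TL|_C)=0$, and $T\to H^0(\cN_L(-1)|_C)$ is onto. By proposition \ref{empty}, all summands of $\cN_L(-1)|_C$ have positive degree, so its sections generate the $1$-jets at $v$. This means that $\II'(u,T')=N'$, contrary to the choice of $u$.

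So $C$ is singular at $v$. It is not a double line, since $u$ is not on a tangent line to $B$. Thus $C$ is a pair of lines through $v$, belonging to components $B_1$ and $B_2$ whose join has dimension $2k+1$.

All pairs of distinct lines through $v$ are smooth points of the Hilbert scheme. So all those given by $B_1\times B_2$ belong to the component $\overline\cC$. If $\II'(a,a')\neq0$, then $\ell_a\cup\ell_{a'}$ is in $\cC$. By proposition \ref{empty}, the space $N'_a\cap N'_{a'}$ of sections of $\cN_L(-2)$ on this conic has dimension one. As $N'_a$ and $N'_{a'}$ have dimension $k+2$, their sum is $N'$. \fin

\begin{prop}\label{bound}
We have $k\leq1$, that is, $\nu=3$ or $\nu=5$.
\end{prop}

\dem Suppose that $k\geq2$, and fix a general $a'\in B_2$. The linear forms on $N'$ which vanish on $N'_{a'}$ give $k+1$ quadrics containing $B$ and singular at $a'$. They define a cone over a scheme $V\subset\p^{2k+1}$.

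Let $a\in B_1$ satisfy $\II'(a,a')\neq0$. By lemma \ref{transversal}, our quadrics have independent differentials at $a$. So $V$ is smooth of dimension $k$ at the image of $a$. As $a'\notin\widehat T_aB$, the projection $B_1\dashrightarrow V$ from $a'$ is \'etale at $a$.

Assume first that $B_1\neq B_2$. These components are disjoint, so no line of $B$ joins them, and the projection is \'etale everywhere. As $V$ is connected, it is onto. The line joining $a'$ to any other point of $B_2$ therefore meets $B_1$. This line has three points in the base locus of $\II'$, so it lies in $B$, a contradiction.

Assume now that $B_1=B_2$. The Poincar\'e residue of our $k+1$ quadrics pulls back to a rational $k$-form $\omega$ on $B_1$. Apart from $a'$, all its zeros and poles lie on lines of $B_1$ through $a'$. If such a line exists, there is also a line through a second general point $a$. That line is free, so it has negative canonical degree and meets the divisor of $\omega$. The tangent spaces at $a$ and $a'$ then meet. By Terracini's lemma, this contradicts $\dim\Sec(B_1)=2k+1$.

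So there is no such line, and $\omega$ is regular on $B_1$. Since $k\geq2$, it vanishes on the exceptional divisor of the blow-up of $a'$. But $B_1$ is not linear, so the projection is an immersion at a general point of this divisor. In affine coordinates $y_i$ on $\p^{2k+1}$, some $dy_{i_1}\wedge\dots\wedge dy_{i_k}$ is therefore non-zero at that point. By definition of the residue, this form is the product of $\omega$ by a Jacobian minor, which is regular. This is a contradiction. \fin

\section{Classification of LQEL manifolds}

From now on $X$ is a linearly normal LQEL manifold with any $\delta\geq3$, and is not a quadric. Let me recall the three models $X_0$ (cf \cite{zak,lm}):
$$
\begin{array}{c|c|c|c}
X_0&\delta_0&L_0&W_0\\\hline
G(2,r)&4&\p^1\times\p^{r-3}&G(2,r-2)\\
\mathbb S_{10}&6&G(2,5)&\p^4\\
\mathbb{OP}^2&8&\mathbb S_{10}&Q^8
\end{array}
$$
Here $\delta_0$ is the secant defect and $L_0\subset\p(T_0)$ is the variety of lines through a point. The quadrics containing $L_0$ give a map $q:S^2T_0\to N_0$, and $X_0\subset\p(\C\oplus T_0\oplus N_0)$ is the closure of $\{(1,u,q(u,u))\}$. These quadrics make the blow-up of $\p(T_0)$ along $L_0$ a $\p^{\delta_0-1}$-bundle over $W_0\subset\p(N_0)$, and this blow-up is Fano.

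\begin{prop}\label{list}
For one of the three models, $L$ is a transversal linear section of $L_0$ of codimension $c=\delta_0-\delta$.
\end{prop}

\dem Cut $X$ by $\delta-3$ general hyperplanes through $x$. By theorem \ref{russo} we get an LQEL manifold of defect $3$. Its variety of lines $L'\subset\p^{2\nu}$ is a general linear section of $L$. It is linearly normal of dimension $\nu$, and its secant variety is $\p^{2\nu}$. Moreover $\nu\geq2$, since $X$ is not a quadric.

Among the special varieties of theorem \ref{cc}, only the projection of $v_2(\p^\nu)$ with $s=\nu-2$ has these properties. It is a rational normal scroll of degree $\nu+1$, a hyperplane section of $\p^1\times\p^\nu$. In this case $L$ is smooth of minimal degree $\nu+1$, so it is a scroll of dimension at most $\nu+1$. Thus $L=L'$ or $L=\p^1\times\p^\nu$.

Otherwise proposition \ref{bound} applies: $L'$ is a threefold of index $2$ in $\p^6$, or a fivefold of index $3$ in $\p^{10}$. By the Lefschetz theorem and adjunction, $L$ has Picard group $\mathbb Zh$, and is a del Pezzo manifold of degree $5$ or a Fano manifold of index $\dim L-2$ and genus $7$. The former are linear sections of $G(2,5)$ \cite{fujita}, and the latter are linear sections of $\mathbb S_{10}$ \cite{mukai,bkm}. \fin

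It remains to recover $X$ from $L$. For $c=0$ this is a theorem of N.~Mok \cite{mok}, and for hyperplane sections of $G(2,r)$ it is a theorem of J.-M.~Hwang and Q.~Li \cite{hl}. The following argument treats all cases together. Its first step uses continuation along lines, an idea of J.-M.~Hwang and N.~Mok \cite{hm}.

\begin{prop}\label{recognition}
$X$ is a linear section of $X_0$ of codimension $c$.
\end{prop}

\dem Write $T\subset T_0$ and $L=L_0\cap\p(T)$. For $s\geq0$ and all $j$,
\begin{equation}\label{vanishing}
H^1(\cI_L^s(j))=0,\quad\text{and}\quad H^0(\cI_{L_0}^s(j))\to H^0(\cI_L^s(j))\text{ is onto.}
\end{equation}
Indeed, on the blow-up along $L_0$, the sheaf $\cI_{L_0}^s(j)$ corresponds to $\cO(j-2s)\otimes\cO_{W_0}(s)$. This line bundle has no cohomology in degrees $0<i<\delta_0-1$. For $j\geq2s$ this is Kodaira's theorem, and for $j<2s$ it follows from the projective bundle structure. As $c\leq\delta_0-3$, the Koszul complex of the $c$ hyperplanes gives (\ref{vanishing}). It also identifies $H^0(\cI_L(2))$ with $N_0^*$. Note finally that $H^0(\cI_L^s(j))=0$ for $j<2s$, because $\Sec(L)=\p(T)$.

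\medskip
{\it Step 1: every quadric containing $L$ is a component of $\II$.} Blow up $x$, and then the strict transform of the cone of lines through $x$, which is a $\p^1$-bundle over $L$. We get two exceptional divisors $e$ and $E$, where $e$ is the blow-up of $\p(T)$ along $L$. On each line, the normal bundle of the strict transform of the cone is a sum of copies of $\cO(-1)$. So $E$ is a $\p^1$-bundle over $E\cap e$, and $h,e,E$ have degrees $1,1,-1$ on its fibres.

Put $\Delta=e+E$ and $\cL_{t,s}=\cO(t(h-e)-s\Delta)$. This line bundle is trivial on those fibres, so
$$H^i(\Delta,\cL_{t,s})=H^i(e,\cL_{t,s})=H^i(\cI_L^s(s+t)).$$
A quadric containing $L$ is thus a section of $\cL_{1,1}$ on $\Delta$. By (\ref{vanishing}), it extends to a section $\sigma$ on the formal completion along $\Delta$.

The formal sections of $\cL_{t,0}$ form a space of dimension at most
$$\sum_{s\leq t}h^0(\cI_L^s(s+t))=O(t^n).$$
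The linear forms vanishing at $x$ already generate a ring of transcendence degree $n+1$. So $\sigma$ is algebraic over this ring, and therefore converges. It defines a holomorphic section of $\cO_X(1)$ on a connected neighbourhood $U$ of the cone of lines.

Let $X^+\to X$ be the normalization of $X$ in the field generated by the quotient of $\sigma$ by a linear form. It has a section over $U$. All lines through a point close to $x$ lie in $U$, and so lift to $X^+$. Consider the points $y\in X^+$ such that every line through the image of $y$ has a lift through $y$. They form a constructible set with non-empty interior, hence a dense one. So the preimage of a general line is a union of sections.

A non-empty branch divisor would be ample, and a general line would meet it transversally at general points. Hence there is no branch divisor. By purity, and since $X$ is simply connected, $X^+=X$. So $\sigma$ is rational. Its polar divisor misses the lines through $x$, and is therefore empty. As $X$ is linearly normal, $\sigma$ is a linear form, whose leading term at $x$ is the given quadric.

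\medskip
{\it Step 2: $X$ degenerates to a linear section of $X_0$.} Let a section of $\cO_X(t)$ have order $j$ at $x$ and order $s$ along $E$. Restricting to a general fibre of $E$, we get $t-j+s\geq0$. So its leading term has multiplicity at least $j-t$ along $L$. For $t=1$ this forces $j\leq2$. By step 1, we can then identify $\p^N$ with $\p(\C\oplus T\oplus N_0)$ in such a way that $X$ is given near $x$ by
$$u\mapsto(1,u,q(u,u)+O(|u|^3)).$$
The flat limit of $X$ under the one-parameter group with weights $0,1,2$ therefore contains the closure $X'$ of $T$ in $X_0$.

For any $t$, the above leading terms extend by (\ref{vanishing}) to forms on $T_0$ of degree $j$ and multiplicity at least $j-t$ along $L_0$. Such a form has degree at most $t$ on every affine line with direction in $L_0$. These are the lines of $X_0$, and a general one meets the divisor $X_0-T_0$ at a general point. So the form is a section of $\cO_{X_0}(t)$. For large $t$ we obtain $h^0(\cO_X(t))\leq h^0(\cO_{X'}(t))$. Hence the flat limit is $X'$.

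The divisor $X_0-T_0$ consists of $W_0$ and of the points $(0,u,z)$ with $[u]\in L_0$ and $z\in q(u,T_0)$. Its intersection with $\p^N$ has dimension $n-1$. So $X_0\cap\p^N$ has the expected dimension, is Cohen--Macaulay, and contains $T$ as a dense open subscheme. It is therefore equal to $X'$.

\medskip
{\it Step 3: small deformations of $X'$ in $\p^N$ are linear sections of $X_0$.} The homogeneous bundles $\cO(1)$ and $\cN_{X_0}(-1)$ are irreducible. In Bourbaki's notation, their weights $(\varpi,\varpi')$ are $(\varpi_2,\varpi_{r-2})$, $(\varpi_5,\varpi_4)$ and $(\varpi_1,\varpi_6)$ for the three models. The bundle $\cN_{X_0}(-i)$ has weight $\varpi'-(i-1)\varpi$, which is dominant for $i=1$. For $2\leq i\leq\delta_0-3$, there is a positive root of height $i-1$ with coefficient $1$ at the node of $\varpi$ and $0$ at the node of $\varpi'$. By Bott's theorem,
$$H^i(\cN_{X_0}(-i))=0\qquad(1\leq i\leq c).$$
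So $H^0(\cN_{X_0})$ maps onto $H^0(\cN_{X_0}|_{X'})$, the tangent space at $X'$ to the Hilbert scheme of $\p^N$.

As $H^1(T_{X_0})=H^1(\cO_{X_0})=0$, every section of $\cN_{X_0}$ comes from an endomorphism of $\C\oplus T_0\oplus N_0$. Thus the map $g\mapsto gX_0\cap\p^N$, from the linear group to the Hilbert scheme, has surjective differential at the identity. Its image contains a neighbourhood of $X'$. By step 2, it contains a variety projectively equivalent to $X$. \fin

Propositions \ref{list} and \ref{recognition}, together with theorem \ref{russo}b, prove the theorem stated at the beginning. Conversely, the three models are LQEL, and so are their general sections. Hence all the listed values of $c$ occur.

\section{Further geometric consequences}

The first statement can be read off the list, since its last two properties pass from the models to their sections.

\begin{coro}
Let $X$ be an LQEL manifold with $\delta\geq3$ which is not a quadric. Then $\delta\leq8$. If $n>16$, then $X$ is isomorphic to a Grassmannian $G(2,r)$ or to a hyperplane section of it. If $X$ is linearly normal, it is QEL and is an intersection of quadrics.
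\end{coro}

The quadrics can also be removed from the hypotheses. Any manifold with $\delta\geq3$ has Picard group $\mathbb Zh$ by the Barth--Larsen theorem. It is LQEL if and only if $-K_X=\frac{n+\delta}{2}h$ \cite[Proposition 4.1]{irfano}. On the other hand, G.~Scorza's lemma (cf \cite[Chapter 3]{book}) says that a secant defective manifold with $\Sec(X)\neq\p^N$ is LQEL as soon as its projection from a general tangent space has a generically finite Gauss map. So we get the

\begin{coro}
Let $X\subsetneq\p^N$ be smooth, non-degenerate and linearly normal, with $\delta\geq3$.
\begin{itemize}
\item[(i)] If $X$ is Fano of index $(n+\delta)/2$, then $X$ belongs to the list of the theorem.
\item[(ii)] If $\Sec(X)\neq\p^N$ and the general tangential projection of $X$ has a generically finite Gauss map, then $X$ is a linear section of $\mathbb{OP}^2$ or of some $G(2,r)$ with $r\geq6$.
\end{itemize}
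\end{coro}

R.~Lazarsfeld and A.~Van de Ven asked whether a manifold with $\Sec(X)\neq\p^N$ can have $\delta>8$ \cite{lvdv}. Part (ii) answers this when the tangential projection is not developable. I do not settle the developable case.

Finally, a Severi variety is LQEL with $n=2\delta$ and $\Sec(X)\neq\p^N$ (cf \cite[\S1]{chaput}). The only members of the list with these two properties are $G(2,6)$ and $\mathbb{OP}^2$. This recovers the homogeneity and the classification of Severi varieties of dimension greater than four.

\begin{thebibliography}{99}

\bibitem{bbfgk} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler, O.~Gabber, L.~Kaup, {\it Rel\`evement de cycles alg\'ebriques et homomorphismes associ\'es en homologie d'intersection}, Ann. of Math. 141 (1995).

\bibitem{bkm} A.~Bayer, A.~Kuznetsov, E.~Macr\`i, {\it Mukai models of Fano varieties}, preprint, 2025.

\bibitem{birkar} C.~Birkar, {\it Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

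\bibitem{chaput} P.-E.~Chaput, {\it Severi varieties}, Math. Z. 240 (2002).

\bibitem{fu} B.~Fu, {\it Inductive characterizations of hyperquadrics}, Math. Ann. 340 (2008).

\bibitem{fujita} T.~Fujita, {\it Classification theories of polarized varieties}, Cambridge University Press, 1990.

\bibitem{hl} J.-M.~Hwang, Q.~Li, {\it Characterizing symplectic Grassmannians by varieties of minimal rational tangents}, J. Differential Geom. 119 (2021).

\bibitem{hm} J.-M.~Hwang, N.~Mok, {\it Cartan--Fubini type extension of holomorphic maps for Fano manifolds of Picard number 1}, J. Math. Pures Appl. 80 (2001).

\bibitem{ir2} P.~Ionescu, F.~Russo, {\it Varieties with quadratic entry locus, II}, Compositio Math. 144 (2008).

\bibitem{ircc} P.~Ionescu, F.~Russo, {\it Conic-connected manifolds}, J. Reine Angew. Math. 644 (2010).

\bibitem{irdd} P.~Ionescu, F.~Russo, {\it On dual defective manifolds}, Math. Res. Lett. 21 (2014).

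\bibitem{irfano} P.~Ionescu, F.~Russo, {\it Remarks on defective Fano manifolds}, arXiv:1702.00625.

\bibitem{lm} J.~M.~Landsberg, L.~Manivel, {\it On the projective geometry of rational homogeneous varieties}, Comment. Math. Helv. 78 (2003).

\bibitem{lvdv} R.~Lazarsfeld, A.~Van de Ven, {\it Topics in the geometry of projective space. Recent work of F.~L.~Zak}, DMV Seminar 4, Birkh\"auser, 1984.

\bibitem{mok} N.~Mok, {\it Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents}, AMS/IP Stud. Adv. Math. 42, 2008.

\bibitem{mukai} S.~Mukai, {\it Biregular classification of Fano 3-folds and Fano manifolds of coindex 3}, Proc. Nat. Acad. Sci. USA 86 (1989).

\bibitem{nash} O.~Nash, {\it K-theory, LQEL manifolds and Severi varieties}, Geom. Topol. 18 (2014).

\bibitem{russo} F.~Russo, {\it Varieties with quadratic entry locus, I}, Math. Ann. 344 (2009).

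\bibitem{book} F.~Russo, {\it On the geometry of some special projective varieties}, Springer, 2016.

\bibitem{zak} F.~L.~Zak, {\it Tangents and secants of algebraic varieties}, Transl. Math. Monographs 127, AMS, 1993.

\end{thebibliography}

\end{document}
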